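# Transfinite asymptotic dimension of groups and graphs, and property A without finite decomposition complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an ordinal below ω² is the transfinite asymptotic dimension of a finitely generated group if and only if it is zero or a successor. We determine all values of this dimension on geodesic spaces, and realize them by bounded degree graphs of arbitrarily slow superpolynomial growth. The same obstruction gives a bounded degree graph with property A but without straight finite decomposition complexity. It also shows that Thompson's group F has neither asymptotic property C nor finite decomposition complexity.

## 1. Introduction

Radul [R] extended asymptotic dimension to an ordinal invariant, trasdim, which differs from ∞ exactly for spaces with asymptotic property C.

**Previous results.** Wu and Zhu [WZ1] disproved Satkiewicz's omega conjecture by constructing a space whose trasdim and complementary-finite asymptotic dimension (coasdim) both equal ω+1. They then realized ω+k and ω·2 [WZ2]. The best realization theorem known to us is due to Wu, Zhu and Radul [WZR]: for every countable ordinal ξ there is a metric space with trasdim = coasdim = ξ. These spaces are unions of skeleta of grids. They are not groups, and for ξ>ω they do not have bounded geometry. For groups, Zhu and Wu [ZW] proved the upper bound trasdim(ℤ≀ℤ) ≤ ω+1.

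Asymptotic property C and finite decomposition complexity (FDC, see [GTY]) each imply straight finite decomposition complexity (sFDC), which implies property A. Dranishnikov and Zarichnyi [DZ] proved these implications and left open whether the last one is reversible. Thompson's group F was known to fail FDC for the non-proper word metric of its standard infinite generating set [WC].

**New results.** Groups always carry proper left-invariant metrics, and limit ordinals are nonzero.

**Theorem A.** For all integers k≥0 and n≥1 there is an elementary amenable group of type $F_n$ with trasdim equal to ω·k+n. In particular, it is finitely generated, and finitely presented if n≥2. The trasdim of a finitely generated group is never a limit ordinal. Moreover, trasdim(ℤ≀ℤ)=ω+1.

Fix any function g with g(r)→∞. Call a connected graph of bounded degree *g-small* if $\sup_x|B(x,r)|\le r^{g(r)}$ for all large r.

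**Theorem B.** For every countable successor ordinal ξ there is a g-small graph with trasdim = coasdim = ξ. The values of trasdim on geodesic spaces are exactly 0, the countable successor ordinals, and ∞. Every countable ordinal is the common value of trasdim and coasdim on some space of bounded geometry.

**Theorem C.** The following spaces fail sFDC. Hence they fail FDC and have trasdim = ∞.

1. Some g-small graph.
2. Every group of type $FP_\infty$ that contains $\mathbb Z^N$ for all N, in particular Thompson's group F.

Graphs of uniformly subexponential growth have property A [T, Theorem 6.1]. Taking g(r)=log r, we conclude that **property A implies none of sFDC, FDC and asymptotic property C, even for bounded degree graphs**. This answers the question of [DZ]. The condition g(r)→∞ cannot be dropped, since graphs of polynomial growth have finite asymptotic dimension [P].

We also prove that every countable solvable group has asymptotic property C (Corollary 4.2). We do not determine which successor ordinals above ω² occur for finitely generated groups.

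## 2. Preliminaries

A family of sets is *r-disjoint* if distinct members are at distance >r. Using ≥r instead gives the same invariants. The *r-components* of a set are its classes under chains with steps of length ≤r.

A sequence $(r_1,\dots,r_k)$ of positive integers is *good* for a nonempty space X if X is covered by uniformly bounded families $\mathcal U_1,\dots,\mathcal U_k$ with $\mathcal U_i$ being $r_i$-disjoint. Otherwise it is *bad*. The bad sequences form a tree T(X), rooted at the empty sequence.

The rank of a node in a tree is the supremum of rk(c)+1 over its children c. It is ∞ if an infinite branch passes through the node. We use Satkiewicz's description of Radul's invariant [S, §1.2]:

$$\operatorname{trasdim}X=\text{the rank of the root of }T(X).$$

This is a coarse invariant, it is monotone under subspaces, and it agrees with asdim when either is finite. If a map f of trees sends children of each node v to children of f(v), then rk(v) ≤ rk(f(v)), by induction on rank.

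The invariant coasdim is defined by coasdim ∅=−1 and the following rule. For μ zero or a limit ordinal, coasdim X ≤ μ+n if, for every r, there are n+1 uniformly bounded r-disjoint families such that the complement of their union has coasdim <μ.

It too is a monotone coarse invariant extending asdim. On a finite union, each of asdim and coasdim is the maximum of its values on the pieces [WZ3]. Also trasdim ≤ coasdim [WZ2, §3].

A space X has *sFDC* if for every sequence $R_1<R_2<\cdots$ there are n and families $\mathcal V_0=\{X\},\mathcal V_1,\dots,\mathcal V_n$ such that $\mathcal V_n$ is uniformly bounded and each member of $\mathcal V_{i-1}$ is the union of two $R_i$-disjoint subfamilies of $\mathcal V_i$.

We identify a connected graph with its vertex set under the path metric. The next lemma is elementary and may be known.

**Lemma 2.1.** The trasdim of a connected graph, and hence of a geodesic space, is not a limit ordinal.

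*Proof.* Every geodesic space is quasi-isometric to a connected graph X. We may assume that X is unbounded.

Suppose that $(1,r_2+2r_1,\dots,r_k+2r_1)$ is good, with families $\mathcal U_i$. Replace the members of $\mathcal U_2,\dots,\mathcal U_k$ by their $r_1$-neighbourhoods, and delete these neighbourhoods from the members of $\mathcal U_1$. If two undeleted points are at distance ≤$r_1$, a geodesic between them misses the original members of $\mathcal U_2,\dots,\mathcal U_k$. It therefore lies in a single member of $\mathcal U_1$. Thus $(r_1,\dots,r_k)$ is good.

The contrapositive gives a map from the subtree of T(X) at $(r_1)$ to the subtree at (1). So (1) has the largest rank among the children of the root, and the root has rank rk((1))+1. ∎

From now on, metrics are integer-valued and balls are finite.

## 3. The obstruction

### Planes

Let $C_k(X)$ be the $\mathbb F_2$-vector space with basis $X^{k+1}$, with the usual boundary and augmentation. **All chain maps are required to preserve augmentation.**

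A *complex of mesh ≤s* is a set E of tuples of diameter ≤s that is closed under taking faces. It spans a subcomplex $C_*(E)$. A chain map Φ into $C_*(X)$ has *displacement ≤t* if every vertex of Φ(σ) is within t of some vertex of σ.

An *infinite chain* is a possibly infinite formal sum of tuples of uniformly bounded diameter. Because balls are finite, boundaries and maps of bounded displacement extend to infinite chains.

Fix a coarse embedding $\iota:\mathbb Z^N\to X$, and let $\mathbb Z^k\subset\mathbb Z^N$ be spanned by the first k basis vectors. A chain is *near* $\mathbb Z^k$ if its vertices lie within bounded distance of $\iota(\mathbb Z^k)$. Let

$$c_k=\sum_{y\in\mathbb Z^k}\ \sum_{\pi\in S_k}(y,\ y+e_{\pi(1)},\ \dots,\ y+e_{\pi(1)}+\dots+e_{\pi(k)})$$

be the fundamental cycle of the standard triangulation of $\mathbb R^k$, with $c_0=(0)$. The part $c_k^{\ge0}$ with $y_k\ge0$ satisfies $\partial c_k^{\ge0}=c_{k-1}$.

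A *k-plane* is a cycle $\iota c_k+\partial w$, where w is an infinite chain near $\mathbb Z^k$.

**Lemma 3.1.** Let z be a k-plane in a complex E of mesh ≤s.

(a) If $\Phi:C_{\le k}(E)\to C_{\le k}(X)$ is a chain map of bounded displacement, then Φz is a k-plane.

(b) Let k≥1 and t≥0, and let $\mathcal U$ be uniformly bounded and 2(s+t)-disjoint. Then E contains a (k−1)-plane whose vertices are vertices of z at distance >t from $\bigcup\mathcal U$.

(c) z≠0.

*Proof.* (a) For a tuple σ with first vertex x, define inductively $h\sigma=x*(\Phi\sigma+\sigma+h\partial\sigma)$, where $x*$ prepends x to each tuple. Then $\Phi+\mathrm{id}=\partial h+h\partial$, and h has bounded displacement. Hence $\Phi z=z+\partial hz$, with hz near $\mathbb Z^k$.

(b) Choose $p:X\to\mathbb Z^N$ so that $\iota p(x)$ is a nearest point of $\iota(\mathbb Z^N)$ to x. The (s+t)-neighbourhoods of the members of $\mathcal U$ are pairwise disjoint. Let H be the union of $\{x:p(x)_k>0\}$ and all these neighbourhoods that meet it. Each neighbourhood is then contained in H or disjoint from H.

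For a chain u, let $u^+$ be the sum of its tuples having a vertex in H. Put
$$z'=\partial(z^+)=\partial(z+z^+).$$
Every vertex v of z′ lies outside H and within s of H. So B(v,s) is contained in none of the neighbourhoods, and $d(v,\bigcup\mathcal U)>t$.

It remains to show that z′ is a plane. If x is within a fixed distance of ι(y), then |p(x)−y| is bounded. Since $\mathcal U$ is uniformly bounded, such an x lies in H when $y_k$ is sufficiently positive, and outside H when $y_k$ is sufficiently negative.

Write $z=\iota c_k+\partial w$. The preceding observation shows that both
$$(\iota c_k)^++\iota c_k^{\ge0}\qquad\text{and}\qquad(\partial w)^++\partial(w^+)$$
are near $\mathbb Z^{k-1}$. For the second chain, note that only tuples of w meeting both H and its complement contribute. If w′ is the sum of these two chains, then $z'=\iota c_{k-1}+\partial w'$.

(c) A chain near $\mathbb Z^0$ is finite, so a 0-plane has augmentation 1. For k≥1, apply (b) repeatedly with $\mathcal U=\varnothing$. ∎

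### Towers

Let $s_1\le\dots\le s_N$ be positive integers. An *$(s_1,\dots,s_N)$-tower* in X consists of:

- complexes $E_k$ of mesh ≤$s_k$, for 1≤k≤N;
- chain maps $\psi_k:C_{\le k-1}(E_k)\to C_{\le k-1}(E_{k-1})$ of displacement ≤$s_k$, for 2≤k≤N;
- an N-plane in $E_N$, for some coarse embedding of $\mathbb Z^N$.

The next proof is a chain-level version of the successive partitions used in [WZ2, WZR].

**Proposition 3.2.** If X has an $(s_1,\dots,s_N)$-tower, then $(2s_1,4s_2,\dots,2Ns_N)$ is bad.

*Proof.* Let $\mathcal U_k$ be uniformly bounded and $2ks_k$-disjoint. Start with the N-plane $z_N$. Given a k-plane $z_k$ in $E_k$, apply Lemma 3.1(b) to $\mathcal U_k$ with $t=(k-1)s_k$, obtaining $z'_{k-1}$. If k≥2, continue with the plane $z_{k-1}=\psi_kz'_{k-1}$.

The plane $z'_0$ has a vertex x. For every k, this vertex is within $s_2+\dots+s_k\le(k-1)s_k$ of a vertex of $z'_{k-1}$. Hence no $\mathcal U_k$ covers x. ∎

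**Theorem 3.3.** Suppose that there is an infinite sequence $s_1\le s_2\le\cdots$ such that X has an $(s_1,\dots,s_N)$-tower for every N. Then X fails sFDC.

This is a coarse analogue of Kropholler's theorem on hierarchically decomposable groups of type $FP_\infty$ [K], which suggested it.

*Proof.* Define
$$t_0=0,\qquad t_{i+1}=t_i+(2^i+2)s_{2^{i+1}},\qquad R_i=2t_i.$$
Suppose that X has a decomposition of depth n for this sequence. Record it as a rooted tree. Each node a has a nonempty set $V_a$, and the root has the set X. The children of a node at level i form two $R_{i+1}$-disjoint families with union $V_a$. The sets at level n are uniformly bounded.

Let $K_i$ be the simplicial complex of all nonempty sets of at most $2^i$ nodes of level i. Its ordinary simplicial chain complex $O_*(K_i)$ over $\mathbb F_2$ vanishes in degrees ≥$2^i$.

Take a tower with $N=2^n$. For 0≤i≤n we construct a chain map
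$$\varphi_i:C_*(E_{2^i})\to O_*(K_i)$$
such that
$$d(V_a,x)\le t_i\quad\text{for every node }a\text{ occurring in }\varphi_i(\sigma)\text{ and every vertex }x\text{ of }\sigma.\tag{1}$$
The complex $K_0$ is a point, and we take $\varphi_0$ to be the augmentation.

Given $\varphi_i$, put $e=2^i$, $s=s_{2e}$ and $u=t_i+(e+1)s$. In degrees ≤e, set $\varphi'=\varphi_i\psi_{e+1}\cdots\psi_{2e}$. This map vanishes in degree e. Extending it by zero therefore gives a chain map on all of $C_*(E_{2e})$.

Let $D\subset O_*(K_i)\otimes C_*(E_{2e})$ be the subcomplex spanned by those τ⊗σ for which $d(V_a,x)\le u$ for all a∈τ and all vertices x of σ. The Alexander–Whitney formula
$$(x_0,\dots,x_m)\longmapsto\sum_{j=0}^m\varphi'(x_0,\dots,x_j)\otimes(x_j,\dots,x_m)$$
defines a chain map. Its image lies in D, by (1) and because $\psi_{e+1}\cdots\psi_{2e}$ has displacement ≤es.

For a basis element τ⊗σ of D, let Γ(τ,σ) be the set of children b of nodes of τ such that $V_b$ is within u of some vertex of σ. This set is nonempty, and it can only shrink when we pass to faces. Any two of its sets $V_b$ are within $2u+s\le R_{i+1}$ of each other. So each node of τ contributes at most two children, and $|\Gamma(\tau,\sigma)|\le2e$.

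Thus Γ(τ,σ) is a simplex of $K_{i+1}$. The acyclic carrier theorem gives a chain map $D\to O_*(K_{i+1})$ carried by these simplices. Let $\varphi_{i+1}$ be the composite. It satisfies (1) because $u+s=t_{i+1}$.

Finally, order the nodes of level n and choose a point in each of their sets. This turns $\varphi_n$ into a chain map $C_*(E_N)\to C_*(X)$ of bounded displacement that vanishes in degree N. By Lemma 3.1(a), zero is an N-plane. This contradicts Lemma 3.1(c). ∎

### Towers in groups

A *flag* in a countable group G is a sequence of subgroups $H_1\ge\dots\ge H_N$ such that each $H_j$ is of type $FP_j$ and contains $\mathbb Z^j$. Repetitions are allowed. The flags, including the empty one, form a tree.

**Proposition 3.4.** Each flag gives an $(s_1,\dots,s_N)$-tower in G, where $s_j$ depends only on $H_1,\dots,H_j$. Consequently, trasdim G is at least the rank of the tree of flags.

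*Proof.* For each subgroup H of type $FP_j$, fix a free resolution $P_*$ of $\mathbb F_2$ over $\mathbb F_2H$ that is finitely generated in degrees ≤j. Since $C_*(H)$ is also a free resolution, there are equivariant chain maps $C_*(H)\to P_*\to C_*(H)$. Fix such maps and call their composite $\rho_{H,j}$.

By finite generation, all tuples occurring in its image in degrees ≤j have diameter at most some a(H,j). In each degree there are only finitely many H-orbits of tuples in H of a given diameter. So, in degrees ≤j, the map $\rho_{H,j}$ has bounded displacement on every complex of bounded mesh in H.

Let $E_j$ consist of all tuples in $H_j$ of diameter ≤$a(H_j,j)$. Let $\psi_j$ be the restriction of $\rho_{H_{j-1},j-1}$. An injective homomorphism $\iota:\mathbb Z^N\to H_N$ is a coarse embedding, and $\rho_{H_N,N}(\iota c_N)$ is an N-plane in $E_N$ by Lemma 3.1(a).

Let $s_j$ be the least positive integer bounding $a(H_j,j)$ and, if j≥2, also $s_{j-1}$ and the displacement of $\psi_j$. Proposition 3.2 now maps the tree of flags to T(G), sending children to children. ∎

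**Proof of Theorem C(2).** Apply Proposition 3.4 to the flags (G,…,G), and then apply Theorem 3.3. Thompson's group F is of type $FP_\infty$ [BG]. It contains $\mathbb Z^N$, generated by N nontrivial elements with disjoint supports. ∎

Since sFDC passes to subspaces, every countable group containing F also fails it. This includes Thompson's groups T and V.

## 4. An upper bound for group extensions

**Theorem 4.1.** Let $1\to K\to G\xrightarrow{\pi}Q\to1$ be an extension of countable groups.

(a) If K is locally finite, then trasdim G ≤ trasdim Q.

(b) If K is locally virtually nilpotent, then trasdim G ≤ ω + trasdim Q.

The idea of using one family at a small scale to reduce the number needed at a large scale comes from Yamauchi [Y]. We implement it by choosing random radii.

*Proof.* Give Q the quotient metric, so that π is 1-Lipschitz. Let $\mathcal U$ be a uniformly bounded r-disjoint family of nonempty sets in Q, and put $W=\pi^{-1}(\bigcup\mathcal U)$.

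**Claim.** There is d such that, for every R, the set W is covered by one r-disjoint family and d further R-disjoint families, all uniformly bounded. If K is locally finite, we can take d=0.

Choose a finite set $A\subset G$ mapping bijectively onto the ball about 1 in Q of radius $\sup_U\operatorname{diam}U$. Choose $g_U\in\pi^{-1}(U)$. Each $w\in\pi^{-1}(U)$ is uniquely of the form $g_Uka$ with k∈K and a∈A. Put θ(w)=(U,k).

Let $S=K\cap A\,B(1,r)A^{-1}$, a finite symmetric set. Let Γ be the graph on $\mathcal U\times K$ joining (U,k) to (U,ks) for s∈S. The map θ:W→Γ has the following properties:

- its fibres have at most |A| points;
- points at distance ≤r have equal or adjacent images;
- preimages of balls of any fixed radius are uniformly bounded.

Every component of Γ is a Cayley graph of ⟨S⟩. If this group is finite, the r-components of W are uniformly bounded, and we are done. Otherwise, by the Bass–Guivarc'h theorem, balls of radius L in Γ have cardinality between two positive constant multiples of $L^d$, for some integer d≥1.

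Fix R and put $V=|B_G(1,dR)|$. For a large integer L, choose a maximal set $\mathcal N\subset\Gamma$ with pairwise distances >L. By volume comparison, each ball of radius 2L contains at most C points of $\mathcal N$, where C is independent of L.

For $x\in\mathcal N$, choose $t_x$ independently and uniformly in {L+1,…,2L}. Put
$$Z_x=\{w\in W:d_\Gamma(x,\theta(w))=t_x\},\qquad Z=\bigcup_xZ_x.$$
The r-components of W∖Z are uniformly bounded. Indeed, the image of a chain starts within L of some $x\in\mathcal N$ and cannot cross the sphere of radius $t_x$ about x.

For w∈W, consider the event that B(w,dR) meets at least d+1 of the sets $Z_x$. It depends on at most CV variables $t_x$, and each corresponding $Z_x$ meets the ball with probability ≤V/L. Its probability is therefore at most $p=(CV^2/L)^{d+1}$.

Each variable is involved in $O(L^d)$ events. So each event shares variables with at most $\Delta=O(L^d)$ others. For large L we have $\mathrm e\,p(\Delta+1)\le1$. By the Lovász local lemma [AS], any finitely many of the events can be avoided simultaneously. By compactness, all of them can. Fix such a choice of radii.

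For y∈Z and 0≤j≤d, let $I_j(y)=\{x:d(y,Z_x)\le jR\}$. These d+1 sets are nested and nonempty, and have at most d elements. Hence $I_j(y)=I_{j+1}(y)$ for some j<d. For fixed j, the sets
$$\{y\in Z:I_j(y)=I_{j+1}(y)=I\},\qquad I\subset\mathcal N,$$
are uniformly bounded. They are R-disjoint, because d(y,y′)≤R implies $I_j(y)\subset I_{j+1}(y')$ and $I_j(y')\subset I_{j+1}(y)$. This proves the claim.

Now let σ be good for Q, and apply the claim to each family in a corresponding cover. In case (a), σ is good for G, as required.

In case (b), there is m such that every extension of σ by m terms is good for G. Thus every node of T(G) outside T(Q) has finite rank in T(G). By induction on β, a common node of rank β in T(Q) has rank at most ω+β in T(G). Apply this to the root. ∎

**Corollary 4.2.** A countable solvable group of derived length ℓ has trasdim ≤ ω·ℓ, and hence has asymptotic property C. Also trasdim(ℤ≀ℤ)=ω+1.

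*Proof.* The first assertion follows by induction on ℓ. For ℤ≀ℤ, Theorem 4.1 recovers the upper bound ω+1 of [ZW]. The group contains every $\mathbb Z^N$, so its trasdim is at least ω. Lemma 2.1 excludes the value ω. ∎

## 5. The groups

We use higher versions of Houghton's groups. They are symmetric diagram groups, also called picture groups [F], and are related to the groups of Bieri and Sach [BS]. We prove the properties we need.

Let ℕ={0,1,…}, fix k≥1 and h≥2, and put $\Omega=\{1,\dots,h\}\times\mathbb N^k$. A *j-block*, or block of type j, is an injection $b:\mathbb N^j\to\Omega$, where 0≤j≤k.

For j≥1, *splitting* b replaces it by the j-block $y\mapsto b(y+e_1)$ and the (j−1)-block $z\mapsto b(0,z)$. The inverse operation, *merging*, applies to any j-block and (j−1)-block with disjoint images.

The *root frame* consists of the h blocks $y\mapsto(i,y)$ of type k. A *frame* is a set of blocks obtained from it by finitely many splittings and mergings. The images of its blocks partition Ω, and exactly h of its blocks have type k.

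Write u≤v if v is obtained from u by splittings. Two refinements of the same frame have a common refinement, obtained by taking unions of the splitting trees. It follows that any two frames have a common upper bound.

Refinements of the root frame are called *standard*. For j≥1, their j-blocks have the form
$$y\mapsto(p,y+ae_1),\qquad p\in P_j:=\{1,\dots,h\}\times\mathbb N^{k-j},\quad a\in\mathbb N.\tag{2}$$

Let G(k,h) be the group of permutations of Ω that preserve the set of frames under composition. Composition commutes with splitting and merging. So any type-preserving bijection between two frames defines an element of G(k,h). Conversely, by common refinement, every element carries some standard frame to a standard frame. In particular, G(k,h) is countable, and stabilizers of frames are finite.

**Lemma 5.1.** G(k,h) is elementary amenable, and trasdim G(k,h) ≤ ω·(k−1)+(h−1).

*Proof.* Let $L_j$ consist of the elements that fix pointwise all blocks of type >j in some frame. This condition persists under refinement of the frame. So $L_0\le\dots\le L_k=G(k,h)$ are normal subgroups. The group $L_0$ consists of finitely supported permutations and is locally finite.

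Let j≥1, γ∈G(k,h) and $p\in P_j$. The image under γ of a standard j-block becomes standard after enough splittings. So there are unique $\bar\gamma(p)\in P_j$ and $\tau_\gamma(p)\in\mathbb Z$ such that
$$\gamma(p,y)=(\bar\gamma(p),\ y+\tau_\gamma(p)e_1)\quad\text{whenever }y_1\text{ is sufficiently large}.$$
This defines a homomorphism to $\mathbb Z^{P_j}\rtimes\operatorname{Sym}(P_j)$.

Suppose that a standard frame u witnesses $\gamma\in L_j$. Unless p is the prefix of one of the finitely many j-blocks of u, the points (p,y) with $y_1$ large lie in a block of type >j and are fixed. Thus $L_j$ maps into $(\bigoplus_{P_j}\mathbb Z)\rtimes\operatorname{FSym}(P_j)$, where FSym denotes the finitely supported permutations. This group is locally virtually abelian. The kernel on $L_j$ is $L_{j-1}$, as one sees by splitting the j-blocks of u sufficiently often. Elementary amenability follows.

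In a standard frame, the number of (k−1)-blocks is the sum of the offsets a in (2) over its k-blocks. Elements of G(k,h) preserve this number. Hence, for j=k, we have $\sum_p\tau_\gamma(p)=0$. So $L_k/L_{k-1}$ embeds in $\mathbb Z^{h-1}\rtimes S_h$ and has asdim ≤h−1. Now apply Theorem 4.1(b) k−1 times, and then Theorem 4.1(a). ∎

**Lemma 5.2.** G(k,h) is of type $F_{h-1}$.

*Proof.* We follow the method of Brown, Stein and Farley; see [B, F]. Form a cube complex $\mathcal X$ whose vertices are the frames with at least h blocks of each type. A vertex u and a set of its blocks of positive type span a cube, whose vertices are obtained by splitting subsets of these blocks. Splitting never decreases the number of blocks of any type, so these frames are indeed vertices. The *height* of a vertex is its number of blocks.

*Contractibility.* For a vertex w, the cubes whose top vertex is ≤w form a finite subcomplex. In this subcomplex, the cubes with bottom vertex u≠w are faces of a single cube of positive dimension: split the blocks of u that are not blocks of w. Removing vertices in order of increasing height therefore collapses the subcomplex to w. Every finite subcomplex of $\mathcal X$ lies in one of these, so $\mathcal X$ is contractible.

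*Descending links.* Let v have height >3hk+h. Then v has at least 3h blocks of some type j<k. The simplices of its descending link Λ are the sets of disjoint mergeable pairs whose merging leaves at least h blocks of each type.

Call a pair *preferred* if its types are j+1 and j. For a possibly empty simplex σ with no preferred pairs, let $\Lambda_\sigma$ be the complex of sets of preferred pairs that can be added to σ.

Suppose that |σ|≤h. Then σ leaves unused a≥h blocks of type j+1, because each use of such a block lowers their number by one. It also leaves unused b≥2h blocks of type j. Any h or fewer disjoint preferred pairs of unused blocks can be added to σ.

Thus $\Lambda_\sigma$ has the same (h−1)-skeleton as the a×b chessboard complex. That complex is (ν−2)-connected, where $\nu=\min\{a,b,\lfloor(a+b+1)/3\rfloor\}$ [BLVZ]. Hence $\Lambda_\sigma$ is (h−2)-connected.

The complex Λ is built from $\Lambda_\varnothing$ by attaching, in order of increasing |σ|, the contractible complexes $\sigma*\Lambda_\sigma$ along $\partial\sigma*\Lambda_\sigma$. These attaching complexes are (h−2)-connected. For |σ|≤h this follows from the preceding paragraph. For |σ|>h it holds because ∂σ is a sphere of dimension ≥h−1. Therefore Λ is (h−2)-connected.

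By the Morse lemma [BB], the subcomplex of $\mathcal X$ spanned by vertices of height ≤3hk+h is (h−2)-connected. The group acts on it cocompactly with finite stabilizers, so it is of type $F_{h-1}$ [B]. ∎

**Proof of Theorem A.** Lemma 2.1 and Corollary 4.2 give the last two assertions. For k=0, use $\mathbb Z^n$. For k≥1, we show that
$$\operatorname{trasdim}G(k+1,n+1)=\omega\cdot k+n.$$
By Lemmas 5.1 and 5.2, only the lower bound remains.

Acting on m blocks of type k in a frame shows that G(k+1,n+1) contains G(k,m) for every m≥2. It therefore contains $G(1,2m)\ge G(1,2)^m\ge\mathbb Z^m$ for every m.

We claim that, in any countable group, a flag of length d≤n ending in a copy of G(k+1,n+1) has rank at least ω·k+(n−d). We argue by induction on k. The last term can be repeated until the flag has length n, so it suffices to treat d=n.

If k=1, append m−n copies of a subgroup $\mathbb Z^m$. Since m is arbitrary, the rank is at least ω.

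If k≥2, append G(k,m+1), where m≥n+1. By induction, this child has rank at least ω·(k−1)+(m−n−1). Letting m grow proves the claim.

The one-term flag consisting of G(k+1,n+1) thus has rank at least ω·k+(n−1). Proposition 3.4 completes the proof. ∎

## 6. The graphs

We reduce the degree of $\mathbb Z^N$ in stages, keeping a tower along the way. Give $\mathbb R^m$ and $\mathbb Z^m$ the sup metric. Then $\mathbb Z^m$ is a graph of degree $3^m-1$. For a graph Y, let Cl(Y) be the complex of tuples of diameter ≤1. Put $D_k=(k+1)3^{k+1}$.

**Lemma 6.1.** For each k≥1 there are positive integers $A_k$ and $\beta(k,r)$, r≥1, with the following property. For every connected graph Y of degree ≤$D_{k+1}$ and every integer L≥1, there are a connected graph Y′ and a 1-Lipschitz surjection π:Y′→Y such that:

(a) Preimages of connected sets are connected, and fibres have at most $(A_kL)^{k+1}$ vertices.

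(b) Balls of radius r≤L in Y′ have at most $(k+1)(2r+1)^{k+1}$ vertices. In particular, Y′ has degree ≤$D_k$.

(c) If L≥β(k,r), then Y′ is covered by k+1 r-disjoint families, each member of which lies in a connected set with at most β(k,r) vertices.

(d) There is a chain map $\psi:C_{\le k}(\mathrm{Cl}\,Y)\to C_{\le k}(\mathrm{Cl}\,Y')$ such that π sends every vertex of ψ(σ) to a vertex of σ.

*Proof.* Choose a colouring χ:Y→{1,…,M} that gives different colours to distinct vertices at distance ≤k+1. A greedy colouring allows M≥k+2 to depend only on k.

In $\mathbb R^{k+1}$, consider the hyperplanes
$$\Pi_i=\{z:z_0+z_1i+\dots+z_ki^k=i^{k+1}\},\qquad1\le i\le M.$$
Any k+1 of them have a common point, and no k+2 do. For each nonempty set J of at most k+1 colours, choose $p_J\in\bigcap_{i\in J}\Pi_i$. Let $S_i\subset\Pi_i$ be the convex hull of the points $p_J$ with i∈J.

By compactness, there is ε>0, depending only on k, such that no set of diameter ≤ε meets k+2 of the $S_i$. Put λ=4L/ε and
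$$T_i=\{\lfloor\lambda z\rfloor:z\in S_i\}\subset\mathbb Z^{k+1},$$
with floors taken coordinatewise. Each $T_i$ is connected and has at most $(A_kL)^{k+1}$ points, for a suitable $A_k$. Any two of the $T_i$ intersect. A set of diameter ≤2L meets at most k+1 of them.

Let Y′ have vertices (v,y) with $y\in T_{\chi(v)}$. Join distinct vertices (v,y) and (v′,y′) when d(v,v′)≤1 and |y−y′|≤1. Put π(v,y)=v. Then (a) holds.

A connected set of k+2 vertices in Y has k+2 different colours. This gives the following observation.

(∗) If the second coordinates of a connected subset of Y′ have diameter ≤2L, then the subset has at most k+1 different first coordinates.

Applying (∗) to balls proves (b).

For (c), we use that the Nagata dimension of a finite union is the maximum of the Nagata dimensions of its pieces [LS, §2]. Thus there is a constant c such that, for every real s>0, the set $\bigcup_i\Pi_i$ is covered by k+1 s-disjoint families of sets of diameter ≤cs. After rescaling and rounding, $\bigcup_iT_i$ is covered by k+1 r-disjoint families of sets of diameter ≤δ, where δ=δ(k,r) is an integer independent of L.

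Pull these sets back to Y′ and take their r-components. The r-neighbourhood of each component is connected, and its second coordinates have diameter ≤δ+2r. By (∗), assertion (c) holds with $\beta(k,r)=(k+1)(\delta+2r+1)^{k+1}$.

For (d), let Σ be the geometric simplicial complex of cliques of Y with at most k+1 vertices. Define $f:\Sigma\to\mathbb R^{k+1}$ by sending the barycentre of a clique σ to $\lambda p_{\chi(\sigma)}$ and extending affinely over the barycentric subdivision.

For x∈Σ, choose a vertex v(x) with largest barycentric coordinate. In the subdivision, x is a convex combination of barycentres of cliques containing v(x). Hence $f(x)\in\lambda S_{\chi(v(x))}$, and
$$q(x)=(v(x),\lfloor f(x)\rfloor)$$
is a vertex of Y′.

Regard tuples of Cl(Y) of degree ≤k as affine singular simplices in Σ. Apply a fixed iterate of the barycentric subdivision chain map, so fine that every resulting simplex has f-image of diameter <1. One iterate suffices for all tuples, since there are finitely many colours. Then apply q to the vertices. The resulting tuples lie in Cl(Y′), and this is the required chain map. ∎

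### Assembling the graphs

For a sequence $\tau=(L_1,\dots,L_d)$ of positive integers, put $Y_{d+1}=\mathbb Z^{d+1}$. For k=d,…,1, obtain $Y_k$ from $Y_{k+1}$ by Lemma 6.1 with parameters k and $L_k$. Set $Y_\tau=Y_1$, a graph of degree ≤18.

The composite projection $\pi_k:Y_\tau\to Y_k$ has connected preimages of connected sets. Its fibres have size at most
$$b_k=\prod_{i<k}(A_iL_i)^{i+1}.$$
It is therefore a quasi-isometry, and asdim $Y_\tau=d+1$.

Choose a section of each $\pi_k$, and let $E_k$ be the image of $\mathrm{Cl}(Y_k)$ under it. The maps from Lemma 6.1(d), together with the image of $c_{d+1}$, show that
$$Y_\tau\text{ has a }(2b_1,\dots,2b_{d+1})\text{-tower}.\tag{3}$$
The important point is that $b_k$ depends only on $L_1,\dots,L_{k-1}$.

Choose integers $3\le\ell_1<\ell_2<\cdots$ such that $\ell_i\ge A_i$ and $g(r)\ge2(i+3)^2$ for $r>\ell_i$. Call a tree $\mathcal T$ of finite integer sequences *admissible* if the i-th entry of each sequence is at least $\ell_i$.

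Enumerate its nodes, and glue one vertex of the m-th graph $Y_\tau$ to the vertex $2^m$ of a ray. Call the resulting connected graph $X_{\mathcal T}$. It has bounded degree and contains each $Y_\tau$ isometrically.

**Lemma 6.2.** If $\mathcal T$ is admissible, then $X_{\mathcal T}$ is g-small.

*Proof.* Let $r>\ell_1$, and let i be the largest index with $\ell_i<r$. For a node $\tau=(L_1,\dots,L_d)$, let k be the least index with $L_k\ge r$, or k=d+1 if there is none. Then k≤i+1, and $A_jL_j\le r^2$ for j<k.

Projecting to $Y_k$ shows that an r-ball in $Y_\tau$ has size at most
$$b_k(k+1)(2r+1)^{k+1}\le r^{k^2+k-2}(2r+1)^{2k+1}\le(2r+1)^{(i+3)^2-1}.$$
An r-ball in $X_{\mathcal T}$ is covered by at most 2r+1 sets, each of which is such a ball or a single vertex. Since $2r+1\le r^2$, its size is at most $r^{2(i+3)^2}\le r^{g(r)}$. ∎

**Proof of Theorem C(1).** Let $\mathcal T$ consist of the initial segments of $(\ell_1,\ell_2,\dots)$. By (3), Theorem 3.3 applies to $X_{\mathcal T}$. This graph is g-small by Lemma 6.2. ∎

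**Proposition 6.3.** If $\mathcal T$ is admissible and its rank is an infinite ordinal α, then
$$\operatorname{trasdim}X_{\mathcal T}=\operatorname{coasdim}X_{\mathcal T}=\alpha+1.$$

*Proof.* By (3) and Proposition 3.2, the assignment
$$(L_1,\dots,L_d)\mapsto(4b_1,8b_2,\dots,4(d+1)b_{d+1})$$
maps $\mathcal T$ to $T(X_{\mathcal T})$. It sends children to children and sends the root to the one-term sequence (4). Hence trasdim $X_{\mathcal T}\ge\alpha+1$.

For the upper bound, let $\mathcal F$ be a finite set of nodes, and let $A\subset X_{\mathcal T}$ have finite asymptotic dimension. Write $X(\mathcal F,A)$ for the union of A and all $Y_\tau$ such that τ equals or extends a member of $\mathcal F$.

**Claim.** Suppose that the nodes of $\mathcal F$ have length d and rank ≤μ+m, where m is finite. If μ=0, then $X(\mathcal F,A)$ has finite asymptotic dimension. If μ is a limit ordinal, then its coasdim is at most μ+(d+m+1).

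We use induction on μ. Put e=d+m+1 and fix r. Call τ *small* if $L_k<\beta(k,r)$ for all k≤min(e,|τ|).

If τ is not small, take the least k≤e with $L_k\ge\beta(k,r)$. Then $b_k$ is bounded in terms of e and r. Pulling back the cover from Lemma 6.1(c) covers $Y_\tau$ by at most e+1 r-disjoint families, with a diameter bound independent of τ.

After excluding finitely many of the $Y_\tau$, the others are pairwise more than r apart, so their covers can be combined. Thus e+1 uniformly bounded r-disjoint families cover all of $X(\mathcal F,A)$ except for a subset of $X(\mathcal F',A')$. Here:

- $\mathcal F'$ is the finite set of small nodes of length e extending members of $\mathcal F$;
- A′ is the union of A and finitely many of the graphs $Y_\tau$ under consideration, namely the excluded ones and those with τ small of length <e.

Every node of $\mathcal F'$ has rank <μ. If μ is a limit ordinal, induction gives coasdim $X(\mathcal F',A')<\mu$, as required.

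If μ=0, then $\mathcal F'$ is empty and all the nodes under consideration have length <e. Hence asdim A′ ≤ max(asdim A,e). This bound is independent of r, so $X(\mathcal F,A)$ has finite asymptotic dimension. The claim follows.

Apply the claim with $\mathcal F$ consisting of the root and A equal to the ray. It gives coasdim $X_{\mathcal T}\le\alpha+1$. Since trasdim ≤ coasdim, the proof is complete. ∎

**Proof of Theorem B.** For finite ξ, use $\mathbb Z^\xi$. Every infinite countable ordinal α is the rank of a tree of finite sequences of natural numbers. Adding $\ell_i$ to the i-th entries makes this tree admissible. Lemma 6.2 and Proposition 6.3 then realize α+1.

Together with Lemma 2.1 and Theorem C(1), this gives the list of values on geodesic spaces. No uncountable ordinal occurs because T(X) is countable.

Finally, let μ be a countable limit ordinal. Choose successor ordinals $\xi_i$ increasing to μ, and graphs $X_i$ realizing them, with base points $o_i$. On their disjoint union, multiply the metric of $X_i$ by i. For $x\in X_i$ and $y\in X_j$ with i≠j, put
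$$d(x,y)=i\,d_{X_i}(x,o_i)+i+j+j\,d_{X_j}(o_j,y).$$
At scale r, all points of $X_i$ with i>r are isolated. So the space has bounded geometry, and these points form a single r-disjoint family of singletons. The remaining finite union has coasdim <μ. Hence coasdim ≤μ, while trasdim ≥ sup $\xi_i$ = μ. ∎
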